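\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\Qua{\mathcal{Q}}
\def\Dee{D_{ee}}
\def\Dep{\mathcal{D}}
\def\W{\mathcal{W}}
\def\M{\mathcal{M}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\title[Sharp regularity of the singular strata]{Sharp regularity of the singular strata in the fully nonlinear obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the singular set in the obstacle problem for a convex, uniformly elliptic operator $F$. If $F$ is $C^1$, every stratum is locally covered by a manifold of class $C^{1,\alpha}$ for all $\alpha<1$, and the endpoint $\alpha=1$ can fail. For the Laplacian we reach $C^{1,1}$. Only $C^{1,\log^c}$ was known for the lower strata, even for the Laplacian. We also prove the stratification theorem of Savin-Yu with no smoothness assumption on $F$, so that it applies to the maximal Pucci operator and to Bellman operators.
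\end{abstract}

\maketitle

\section{Introduction}

The \textit{obstacle problem} is the model example of a problem with a free boundary. We consider its fully nonlinear version
\begin{equation}\label{OP}
F(D^2u)=\chi_{\{u>0\}}\quad\text{and}\quad u\ge0\quad\text{in }\Omega\subset\R^d,
\end{equation}
where $d\ge2$. Throughout the paper, $F$ is a function on symmetric matrices such that
\begin{equation}\label{Assumption}
F(0)=0,\quad F\text{ is convex},\quad \Lambda^{-1}\|P\|\le F(M+P)-F(M)\le\Lambda\|P\|\ \text{ for }P\ge0.
\end{equation}
A point of the free boundary $\partial\{u>0\}$ is \textit{singular} if the contact set $K=\{u=0\}$ has zero lower density there. We write $\Sigma(u)$ for the set of such points. At $x\in\Sigma(u)$ one expects the rescalings $r^{-2}u(x+r\,\cdot)$ to converge to a polynomial $p_x(z)=\frac12z\cdot A_xz$ in the class
$$\Qua=\{\tfrac12z\cdot Az:\ A\ge0,\ F(A)=1\}.$$
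Once this is known, $\Sigma(u)$ splits into the \textit{strata}
$$\Sigma^k(u)=\{x\in\Sigma(u):\ \dim\ker A_x=k\},\qquad 0\le k\le d-1.$$

For the Laplacian, Caffarelli \cite{C1,C2} proved that $\Sigma^k(u)$ is locally contained in a $k$-dimensional $C^1$ manifold; see also Monneau \cite{M}. This was improved to $C^{1,\alpha}$ in the plane by Weiss \cite{W}, and to $C^{1,\log^c}$ in all dimensions by Colombo-Spolaor-Velichkov \cite{CSV}. Here $C^{1,\log^c}$ means that the first derivatives have modulus of continuity $C|\log r|^{-c}$. Figalli-Serra \cite{FSe} obtained $C^{1,\alpha}$ for the top stratum, and $C^{1,1}$ for each stratum after removing a lower dimensional set of \textit{anomalous} points. Franceschini-Savin \cite{FSa1,FSa2} showed that the top stratum has no anomalous points, so it is covered by $C^{1,1}$ hypersurfaces. Higher regularity outside a set of dimension $d-2$ is due to Franceschini-Zato\'n \cite{FZ}.

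In the lower strata anomalous points do occur \cite{FSe}. At such a point the rescalings converge more slowly than any power of $r$. To our knowledge, $C^{1,\log^c}$ has remained the best result for the whole of $\Sigma^k(u)$ when $1\le k\le d-2$.

For nonlinear operators, the basic theory is due to Lee \cite{L}. Assuming that $DF$ is H\"older continuous, Savin-Yu \cite{SY1} proved uniqueness of blow-ups, and covered the top stratum by $C^{1,\alpha}$ manifolds and the lower strata by $C^{1,\log^c}$ manifolds. In \cite{SY2} they obtained $C^{1,\alpha}$ for all $\alpha<1$ away from the anomalous points. Their arguments linearize the equation and depend on the differentiability of $F$.

Our first result removes the smoothness assumption from the main theorem of \cite{SY1}.

\begin{thm}\label{Main1}
Let $F$ satisfy \eqref{Assumption} and let $u$ solve \eqref{OP}. Then $u$ has a unique blow-up $p_x\in\Qua$ at each $x\in\Sigma(u)$. Each $\Sigma^k(u)$ is locally covered by a $k$-dimensional $C^{1,\log^c}$ manifold, and $\Sigma^{d-1}(u)$ by a $C^{1,\alpha}$ hypersurface. The exponents $c,\alpha>0$ depend only on $d$ and $\Lambda$.
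\end{thm}

The second result removes the logarithm, and gives the optimal range of exponents for $C^1$ operators.

\begin{thm}\label{Main2}
Suppose in addition that $F\in C^1$. Then, for every $0\le k\le d-1$, the stratum $\Sigma^k(u)$ is locally covered by a $k$-dimensional manifold which is of class $C^{1,\alpha}$ for all $\alpha<1$.

There are such an operator and a solution in dimension $6$ for which $\Sigma^1(u)$ is not locally covered by $C^{1,1}$ curves.
\end{thm}

For the classical problem the endpoint is true.

\begin{thm}\label{Main3}
Let $\Delta u=\chi_{\{u>0\}}$, $u\ge0$. Then $x\mapsto A_x$ is locally Lipschitz on $\bigcup_{k\le d-2}\Sigma^k(u)$, and for $k\le d-2$ the stratum $\Sigma^k(u)$ is locally covered by a $k$-dimensional $C^{1,1}$ manifold.
\end{thm}

With \cite{FSe,FSa2}, this gives $C^{1,1}$ coverings of all strata for the Laplacian. When $DF$ is H\"older continuous, the case $k=d-1$ of Theorem \ref{Main2} essentially follows from \cite{SY2} and \cite{FSa1}; the main content of that theorem is in the lower strata. We do not settle whether the logarithm can be removed for nondifferentiable $F$, or whether $C^{1,1}$ holds for smooth nonlinear $F$.

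Let us describe the ideas. Write $\eps(r)$ for the size of the negative part of $D^2u$ in $B_r$. As observed in \cite[Lemma 5.1, Step 6]{SY1}, the gap between $u$ and an unconstrained solution forces $\eps$ to decrease, so these gaps can be summed over scales by telescoping. We show that this needs only a crude bound $|K\cap B_r|\le C\eps(r)^\theta r^d$. That bound follows from a quantitative form of the convexity argument in \cite{C1}, with no linearization. On the top stratum a sharp bound on the gap is required. We obtain it from an almost concave function that measures how deep a point lies in $K$.

Anomalous points show that Theorems \ref{Main2} and \ref{Main3} cannot come from a better rate of convergence to $p_x$. So we do not compare $u$ with a polynomial. We compare it with its own translate, through
$$w=u(y+\cdot)-u(x+\cdot),\qquad x,y\in\Sigma(u).$$
In the lower strata the contact sets have small capacity at every small scale, so $w$ is almost harmonic relative to its own size. It also vanishes quadratically at $0$. This yields a Monneau-type estimate $|w|\le Cr^{2-\delta}|x-y|$ in $B_r$, in which the slowly decaying terms have cancelled. We then construct the covering manifold scale by scale.

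The paper is organized as follows. Section 2 collects preliminaries. Section 3 proves uniqueness of blow-ups. Sections 4 and 5 treat the top stratum and the lower strata. Section 6 concerns the endpoint $\alpha=1$. In Section 7 we construct the manifolds and prove the three theorems.

\section{Preliminaries and notations}

A constant is \textit{universal} if it depends only on $d$ and $\Lambda$. In Sections 2 to 4, the constants $c,C$ are universal unless indicated otherwise.

\subsection{Convex elliptic operators}
Let $\M^\pm$ be the Pucci operators with constants $\Lambda^{-1},\Lambda$. We use the ABP estimate, the Harnack and weak Harnack inequalities, and the local maximum principle; see \cite[Chapters 3 and 4]{CC}, and \cite{CCKS} for the relation between strong and viscosity solutions.

The Evans-Krylov estimate \cite[Chapter 6]{CC} is used in the following form. If $F(D^2v)=1$ in $B_1$ and $P$ is a quadratic polynomial with $F(D^2P)=1$, then
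\begin{equation}\label{EK}
\|v-P\|_{C^{2,\bar\alpha}(B_{1/2})}\le C\|v-P\|_{L^\infty(B_1)}
\end{equation}
for a universal $\bar\alpha>0$. Also, the equation $F(D^2v)=f$ in a ball, with $f$ bounded and $C^{1,1}$ boundary data, has a unique solution, which is in $W^{2,p}$ for all $p<\infty$ \cite{Wi}. None of these facts requires more than \eqref{Assumption}.

\subsection{The obstacle problem}
Solutions to \eqref{OP} are $C^{1,1}_{loc}$, so the equation holds a.e. Until the end of Section 4, $u$ is a solution in $B_2$ with $u(0)=0$. Then $|D^2u|\le C$ in $B_1$; see \cite{L,FSh}. To \textit{rescale to $r=1$} is to replace $u$ by $r^{-2}u(r\,\cdot)$.

A \textit{supersolution} in $U$ is a function $v\in C(\overline U)\cap W^{2,d}_{loc}(U)$ with $F(D^2v)\le1$ a.e. Translates and convex combinations of supersolutions are supersolutions. Choose a measurable $a(x)$ in the subdifferential $\partial F(D^2u(x))$, and set $Lv=a(x):D^2v$. The eigenvalues of $a$ lie in $[\Lambda^{-1},\Lambda]$, and
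\begin{equation}\label{Lin}
L(v-u)\le F(D^2v)-F(D^2u).
\end{equation}
Thus $L(v-u)\le0$ in $\{u>0\}$ for every supersolution $v$. The maximum principle in $\{u>v\}$ gives the \textit{comparison principle}: a nonnegative supersolution that lies above $u$ on $\partial U$ lies above $u$ in $U$.

Let $\gamma\in[\Lambda^{-1},\Lambda]$ satisfy $F(\gamma I)=1$, and put $q_y=\frac\gamma2|\cdot-y|^2$. Comparison with $q_y$ gives
\begin{equation}\label{Nondeg}
u\le\tfrac\gamma2t^2\text{ on }\partial B_t(y)\quad\Longrightarrow\quad u(y)=0.
\end{equation}

For $r\le1$, let $\eps(r)$ be the least $\eps\ge0$ such that $D^2u\ge-\eps I$ a.e.\ in $B_r$. For a unit vector $e$, put
$$u_{e,\tau}=\tau^{-2}\big(u(\cdot+\tau e)+u(\cdot-\tau e)-2u\big).$$
These functions are bounded, and converge a.e.\ to $\Dee u$ as $\tau\to0$. They satisfy $u_{e,\tau}\ge0$ on $K$ and $Lu_{e,\tau}\le0$ in $\{u>0\}$. Hence $\min\{u_{e,\tau},0\}$ is a viscosity supersolution for $\M^-$, also across the free boundary. Applying the weak Harnack inequality to $\bar\eps+\min\{u_{e,\tau},0\}$ and letting $\tau\to0$, we obtain the following.

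\begin{lem}\label{WH}
If $\eps(r)\le\bar\eps$ and $|\{\Dee u\ge-\bar\eps/2\}\cap B_{r/2}|\ge mr^d$, then $\Dee u\ge-(1-cm^\mu)\bar\eps$ a.e.\ in $B_{r/2}$. Here $\mu\ge1$ is universal.
\end{lem}

The next estimate goes back to \cite{C1,L}. We include a proof to show that it needs no smoothness of $F$.

\begin{lem}\label{AlmostConvex}
We have $\eps(r)\le C|\log r|^{-c}$ for $r\le1/2$.
\end{lem}

\begin{proof}
Rescale to $r=1$ and let $\eps=\eps(1)$. If $y\perp e$ and $|y|\le c\sqrt\eps$, then
$$\int_{-1/4}^{1/4}(\tfrac14-|t|)\Dee u(y+te)\,dt\ge-2u(y)\ge-\eps/64.$$
The weight has integral $1/16$, and $\Dee u\le C$. So $\Dee u(y+te)\ge-\eps/2$ for a set of $t$ of measure at least $c\eps$. Lemma \ref{WH} applies with $m=c\eps^{(d+1)/2}$. It gives $\eps(r/2)\le\eps(r)-c\eps(r)^{1+\mu(d+1)/2}$, and we iterate.
\end{proof}

\begin{lem}\label{EpsByE}
For $p\in\Qua$ and $r\le1$, we have $\eps(r/2)\le Cr^{-2}\|u-p\|_{L^\infty(B_r)}$.
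\end{lem}

\begin{proof}
Rescale to $r=1$, let $E=\|u-p\|_{L^\infty(B_1)}$, and take $a\in\partial F(D^2p)$. Then $a:D^2(u-p)\le0$. Testing with a cutoff bounds this function by $CE$ in $L^1(B_{7/8})$. The Calder\'on-Zygmund estimate bounds $D^2(u-p)$ by $CE$ in weak $L^1(B_{3/4})$, hence in $L^{1/2}(B_{3/4})$. Since $(\Dee u)^-\le|D^2(u-p)|$, it remains to apply the local maximum principle to $(u_{e,\tau})^-$ and let $\tau\to0$.
\end{proof}

\subsection{The thin obstacle problem}
Suppose that $w$ is continuous and superharmonic in $B_1$, nonnegative on $\{x_1=0\}$, and harmonic in $\{x_1\ne0\}\cup\{w>0\}$. Its odd part in $x_1$ is harmonic, and its even part solves the thin obstacle problem. By \cite[Theorem 1]{FSa1}, the latter problem has no nonzero homogeneous solutions of degree in $(2,3)$. Together with Almgren's monotonicity formula \cite[Chapter 9]{PSU}, this gives the following.

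\begin{prop}\label{Thin}
If such a function satisfies $|w|\le1$ and $w=O(|x|^{2+\alpha})$ for some $\alpha>0$, then $|w|\le C|x|^3$, with $C$ depending only on $d$.
\end{prop}

\section{Improvement of convexity and uniqueness of blow-ups}

In this section $0\in\Sigma(u)$. We first bound the size of the contact set by the defect of convexity.

\begin{lem}\label{Volume}
For $r\le1$ we have $|K\cap B_r|\le C\eps(r)^cr^d$.
\end{lem}

\begin{proof}
Let $\tau(r)r$ be the inradius of the convex hull of $K\cap B_r$. Then $|K\cap B_r|\le C\tau(r)r^d$. The function $u+\frac12\eps(r)|x|^2$ is convex in $B_r$, so $u\le\frac12\eps(r)r^2$ on the hull. Since $0\in K$, the hull contains a ball of radius $\tau(r)r/2$ inside $B_{r/2}$. By \eqref{Nondeg}, $K\cap B_{r/2}$ contains a ball of radius $\sigma(r)r/2$, where
$$\sigma(r)=\big(\tau(r)-C_1\sqrt{\eps(r)}\big)^+$$
and $C_1$ is universal. As $D^2u=0$ a.e.\ on $K$, Lemma \ref{WH} gives
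$$\tau(r/2)\ge\sigma(r),\qquad\eps(r/2)\le\big(1-c\sigma(r)^{d\mu}\big)\eps(r).$$

Fix $r$ with $\tau=\tau(r)>0$, and let $\lambda=c(\tau/2)^{d\mu}$. Suppose that $\sqrt{\eps(r)}\le c'\tau^{1+d\mu}$, with $c'$ so small that
$$C_1\sqrt{\eps(r)}\sum_{j\ge0}(1-\lambda)^{j/2}\le\tau/2.$$
By induction, $\eps(2^{-j}r)\le(1-\lambda)^j\eps(r)$ and $\sigma(2^{-j}r)\ge\tau/2$ for all $j$. Then $K$ has positive lower density at $0$, a contradiction. Hence $c'\tau(r)^{1+d\mu}\le\sqrt{\eps(r)}$.
\end{proof}

For $r\le1/10$, we remove the constraint in $B_r$ by solving
$$F(D^2h_r)=\chi_{\{u>0\}\cup B_r}\ \text{ in }B_{4r},\qquad h_r=u\ \text{ on }\partial B_{4r}.$$
By the maximum principle, $h_r\le u$, and $h_r\le h_s$ in $B_{4s}$ for $s<r$. By \eqref{Lin},
\begin{equation}\label{Source}
L(h_r-u)\le\chi_{K\cap B_r}.
\end{equation}
Define the \textit{gap} $G(r)=r^{-2}\max(u-h_r)$. The ABP estimate and Lemma \ref{Volume} give
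\begin{equation}\label{Crude}
G(r)\le C\eps(r)^c.
\end{equation}

The following comparison is adapted from \cite[Lemma 5.1, Step 6]{SY1}.

\begin{lem}\label{Gain}
If $\bar\eps\ge\eps(5r)$, $\bar G\ge G(r)$ and $\bar G>0$, then
$$D^2u\ge-\bar\eps\Big(1-\frac{u-h_r}{\bar Gr^2}\Big)I\quad\text{a.e.\ in }B_{4r}.$$
\end{lem}

\begin{proof}
For $\tau<r$, the function $V=u_{e,\tau}+\bar\eps-\bar\eps(u-h_r)/(\bar Gr^2)$ is nonnegative on $\partial B_{4r}$ and on $K\cap B_{4r}$. In the rest of the ball, $LV\le0$. Thus $V\ge0$, and we let $\tau\to0$.
\end{proof}

\begin{prop}\label{Unique}
There is $p\in\Qua$ such that $E(r):=r^{-2}\|u-p\|_{L^\infty(B_r)}\to0$ as $r\to0$. Moreover, suppose that $R\le1/10$, $\theta\in(0,1]$, and
\begin{equation}\label{GapHyp}
G(r)\le C_0\,\eps(10r)^\theta\quad\text{for all }r\le R.
\end{equation}
Then, with $\alpha>0$ universal and $C$ depending also on $C_0$ and $\theta$,
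\begin{equation}\label{Rate}
E(r)\le C(r/R)^\alpha E(R)+C\eps(10R)^\theta\quad\text{for }r\le R.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{Crude}, the hypothesis \eqref{GapHyp} always holds for some universal $C_0,\theta$. Let $\rho\le1/20$ be a small universal constant, and put
$$r_j=\rho^jR,\quad h_j=h_{r_j},\quad\eps_j=\eps(10r_j),\quad\delta_j=r_j^{-2}\inf_{B_{r_{j+1}/2}}(u-h_j).$$
If $\eps_j=0$ then $\delta_j=0$. Otherwise Lemma \ref{Gain} gives
$$\eps_{j+2}\le\eps(r_{j+1}/2)\le\eps_j\big(1-\delta_j/(C_0\eps_j^\theta)\big),$$
so that $\delta_j\le C_0\eps_j^{\theta-1}(\eps_j-\eps_{j+2})\le C(\eps_j^\theta-\eps_{j+2}^\theta)$. Therefore
\begin{equation}\label{Sum}
\sum_j\delta_j\le C\eps_0^\theta.
\end{equation}
In $B_{r_{j+1}}$, the functions $h_j\le h_{j+1}$ both solve $F(D^2h)=1$, and $h_{j+1}\le u$. The Harnack inequality gives $h_{j+1}-h_j\le C\delta_jr_j^2$ in $B_{r_{j+1}/2}$.

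Take any $P_0\in\Qua$, and let $P_{j+1}$ be the second order Taylor polynomial of $h_j$ at $0$. Set $\eta_j=r_j^{-2}\|h_j-P_j\|_{L^\infty(B_{r_j/2})}$. By \eqref{EK}, once $\rho$ is fixed small,
$$\eta_{j+1}\le\tfrac12\eta_j+C\delta_j,\qquad\|P_{j+1}-P_j\|_{L^\infty(B_{r_j})}\le C\eta_jr_j^2.$$
With \eqref{Sum}, we get $\sum_{i\ge j}\eta_i\le C2^{-j}\eta_0+C\eps_0^\theta$. For $i\ge j$ we have $|P_{i+1}-P_i|\le C\eta_ir_j^2$ in $B_{r_j}$. So $P_j$ converges to a polynomial $p$ with $F(D^2p)=1$, and
$$r_j^{-2}\|u-p\|_{L^\infty(B_{r_j/2})}\le G(r_j)+C\sum_{i\ge j}\eta_i.$$
The right-hand side tends to $0$. Since $u\ge0$ and $u(0)=0$, it follows that $p\in\Qua$, and $p$ does not depend on the choices made. Repeating the argument with $P_0=p$, we have $\eta_0\le E(R)+G(R)$, and \eqref{Rate} follows.
\end{proof}

Taking $R=\sqrt r$ and using Lemma \ref{AlmostConvex}, we find
\begin{equation}\label{LogRate}
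E(r)\le C|\log r|^{-c}\quad\text{for }r\le1/2.
\end{equation}
This estimate and Lemma \ref{Volume} apply around every singular point, uniformly on compact subsets of the domain. In particular $\Sigma(u)$ is relatively closed and $x\mapsto A_x$ is continuous on it. Also, the singular points are exactly the free boundary points with a blow-up in $\Qua$, as in \cite{SY1}.

\section{Quadratic approximation: the top stratum}

In this section $0\in\Sigma^{d-1}(u)$. After a rotation, $p=\frac12\gamma_1x_1^2$ with $\gamma_1\in[\Lambda^{-1},\Lambda]$. We work at scales below a small universal $\bar r$, where $E$ is as small as we wish by \eqref{LogRate}.

\subsection{The sharp bound on the gap}

\begin{defi}
The \textit{depth} of $y$ at scale $r$ is
$$\Dep_r(y)=\sup_v\ \min_{\partial B_r(y)}(v-u),$$
where $v$ ranges over the nonnegative supersolutions in $B_r(y)$ with $v(y)=0$.
\end{defi}

Put $t(r)=r^{-2}\sup_{\overline B_r}\Dep_{3r}$. We record three properties, after rescaling to $r=1$.

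(a) The choice $v=u$ shows that $\Dep_3\ge0$ on $K$. If $y\in\overline B_4$ and $\Dep_3(y)>0$, then comparison with translates of a competitor $v$ shows that $K$ contains the ball of radius $\min\{1,c\Dep_3(y)\}$ about $y$. Since $K\cap B_{10}\subset\{|x_1|\le C\sqrt{E(10)}\}$, it follows that $0\le t(1)\le C\sqrt{E(10)}$.

(b) If $\bar y=\sum s_iy_i$ is a convex combination of points of $\overline B_4$, then
$$\Dep_3(\bar y)\ge\sum s_i\Dep_3(y_i)-8\eps(10).$$
Indeed, if $v_i$ competes at $y_i$, then $\sum s_iv_i(\cdot-\bar y+y_i)$ competes at $\bar y$. Moreover $\sum s_iu(y_i+z)\ge u(\bar y+z)-8\eps(10)$ for $|z|=3$.

(c) We have $G(1)\le5t(1)$. To see this, assume $G=G(1)>0$. By \eqref{Source}, $u-h_1$ attains its maximum at some $y\in K\cap\overline B_1$. Then $v=h_1+G\ge u$ is a supersolution with $v(y)=0$. In $B_4\setminus\overline B_1$ we have $L(v-u)\le0$, so $v-u\ge G(|x|^2-1)/15$ there. This is at least $G/5$ on $\partial B_3(y)$.

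\begin{lem}\label{Sharp}
For $r\le\bar r$ we have $G(r)\le C\eps(10r)$.
\end{lem}

\begin{proof}
We find a universal $\rho\in(0,1/4)$ such that, for $r\le\bar r$,
\begin{equation}\label{Growth}
t(r)>64\rho^{-1}\eps(10r)\quad\Longrightarrow\quad t(\rho r)\ge2t(r).
\end{equation}
This implication can be iterated, while $t$ is bounded by (a). So its hypothesis never holds, and the lemma follows from (c).

We choose $\rho$ first and $\bar r$ afterwards. Rescale to $r=1$, write $t=t(1)$, and pick $y\in\overline B_1$ with $\Dep_3(y)\ge t/2$.

\textit{Step 1: The contact set lies in a wedge.}
Let $s=\rho/4$. By (a) and (b), the compact convex set
$$Z=sy+(1-s)\operatorname{conv}(K\cap\overline B_4)$$
is contained in the interior of $K$. It does not meet the $x_1$-axis, because $0$ is a free boundary point and $u(x_1e_1)>0$ for $0<|x_1|\le4$. Hence there is a unit vector $\nu\perp e_1$ with $x\cdot\nu\ge0$ on $Z$. This gives $x\cdot\nu\ge-\rho/2$ on $K\cap B_4$.

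Let $\kappa=1/(10\Lambda)$ and $X=(X_1,X_2)=(x_1,x\cdot\nu+\rho)$. If $\bar r$ is small, then
$$K\cap B_4\subset\{|X_1|\le\kappa X_2\}.$$

\textit{Step 2: A barrier outside the wedge.}
Consider
$$\psi=|X|^{-\beta}\big(|X|-\sqrt{1+\kappa^2}\,X_2\big),$$
which is positive exactly outside the wedge. When $\beta=0$ we have $\M^-(D^2\psi)=1/(\Lambda|X|)$. By homogeneity and continuity, $\M^-(D^2\psi)\ge0$ in $\{X\ne0\}$ for a small universal $\beta>0$.

Let $\bar y=\rho y$. Since $0\in K$, (b) gives $\Dep_3(\bar y)>\rho t/4$. Take a competitor $v$ at $\bar y$ with $v-u\ge\rho t/4$ on $\partial B_3(\bar y)$. Then $v\ge u$ in this ball, and $L(v-u)\le0$ in its intersection with $\{\psi>0\}$. Hence
$$v-u\ge c\rho t\,\psi\quad\text{in }B_3(\bar y).$$

\textit{Step 3: The depth at scale $3\rho$.}
As in \cite{C2}, we use a paraboloid to gain room where $u$ is small. Let $\tilde v=(1-\lambda)v+\lambda q_{\bar y}$ with $0<\lambda\le1/2$, and consider a point of $\partial B_{3\rho}(\bar y)$.

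If $u<\gamma\rho^2$ at this point, then $\tilde v-u\ge\lambda(q_{\bar y}-u)\ge3\gamma\lambda\rho^2$. If $u\ge\gamma\rho^2$, then $|X_1|\ge\rho/\Lambda$ because $E(4\rho)$ is small. As $|X|\le5\rho$, we get $\psi\ge c\rho^{1-\beta}$, and so
$$\tilde v-u\ge ct\rho^{2-\beta}-C\lambda\rho^2.$$
Choosing $\lambda=c't\rho^{-\beta}$ with $c'$ small, we obtain $t(\rho)\ge c''t\rho^{-\beta}$. Fix $\rho$ so that $c''\rho^{-\beta}\ge2$. By (a), the requirement $\lambda\le1/2$ holds for small $\bar r$. This proves \eqref{Growth}.
\end{proof}

\subsection{Power decay}
We need the Lipschitz estimate of \cite[Lemma 4.2]{SY1}:
\begin{equation}\label{Lip}
|\nabla(u-p)|\le CrE(r)\quad\text{in }B_{r/4}.
\end{equation}
Its proof extends to our setting. Take $r=1$. By Lemma \ref{EpsByE}, $\Dee(u-p)\ge-CE(1)$ in $B_{1/2}$ for $e\perp e_1$. For $a\in\partial F(D^2p)$, write $a=\xi\otimes\xi+a'$ with $\xi=ae_1/\sqrt{a_{11}}$. Then $a'\ge0$ and $a'e_1=0$. So $a:D^2(u-p)\le0$ implies $D_{\xi\xi}(u-p)\le CE(1)$. These one-sided bounds and $|u-p|\le E(1)$ control the first derivatives along $\xi,e_2,\dots,e_d$, which gives \eqref{Lip}.

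\begin{lem}\label{TopConvex}
Given $N\ge1$, there are $c_N,\eps_N\in(0,1/2)$ such that, if $\eps(r)\le\bar\eps\le\eps_N$ and $E(r)\le N\bar\eps$, then $\eps(r/2)\le(1-c_N)\bar\eps$.
\end{lem}

\begin{proof}
Rescale to $r=1$, assume $\bar\eps>0$, and let $w=(u-p)/\bar\eps$. Then $w(0)=0$, $w\ge0$ on $\{x_1=0\}$, and $|\nabla w|\le CN$ in $B_{1/4}$. Let $\kappa=c/N$ with $c$ small. If $\eps_N$ is small, then $u>0$ in $B_1\cap\{x_1>\kappa/4\}$. By \eqref{EK}, the $C^{2,\bar\alpha}$ norm of $w$ in $B_{1/2}\cap\{x_1>\kappa/2\}$ is at most $C_N$.

Fix a unit vector $e$. We claim that $\Dee u(z)\ge-\bar\eps/4$ at some $z\in B_{1/4}\cap\{x_1\ge7\kappa/8\}$. If $|e\cdot e_1|\ge\kappa$, then $\Dee u(\kappa e_1)\ge\gamma_1\kappa^2-C_N\bar\eps\ge0$. Otherwise the segment with endpoints $\kappa e_1\pm e/8$ lies in $\{|x_1-\kappa|\le\kappa/8\}$, and
$$w(\kappa e_1+e/8)+w(\kappa e_1-e/8)-2w(\kappa e_1)\ge-CN\kappa\ge-\tfrac1{256}.$$
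So $\Dee w\ge-1/4$ somewhere on this segment, and the claim follows since $p$ is convex.

Consequently $\Dee u\ge-\bar\eps/2$ in a ball about $z$ whose radius depends only on $N$, $d$ and $\Lambda$. Now apply Lemma \ref{WH}.
\end{proof}

\begin{prop}\label{TopDecay}
There is a universal $\alpha>0$ such that $E(r)\le C(r/R)^\alpha E(R)$ for $r\le R\le\bar r$. If $F\in C^1$, then $E(r)\le C(F,\alpha')r^{\alpha'}$ for every $\alpha'<1$.
\end{prop}

\begin{proof}
By Lemma \ref{Sharp}, \eqref{Rate} holds with $\theta=1$ and a universal constant $C=C_2\ge1$. Let $N=4C_2$, and choose $\rho\le1/20$ with $C_2\rho^\alpha\le1/4$. Put $r_j=\rho^jR/20$ and $\bar\eps_j=(1-c_N)^jCE(R)$. We claim that
$$\eps(10r_j)\le\bar\eps_j\quad\text{and}\quad E(r_j)\le N\bar\eps_j.$$
For $j=0$ this follows from Lemma \ref{EpsByE}. If it holds for $j$, then \eqref{Rate} gives $E(r_{j+1})\le N\bar\eps_j/2\le N\bar\eps_{j+1}$. Lemma \ref{TopConvex} gives $\eps(10r_{j+1})\le\eps(r_j/2)\le\bar\eps_{j+1}$, provided $\bar r$ is small. This proves the first assertion, with a new $\alpha$.

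Now let $F\in C^1$. It suffices to find a universal $C_3$ with the following property: for each $\rho<1/4$, we have $E(\rho r)\le C_3\rho E(r)$ for all $r$ below a threshold depending on $F$ and $\rho$.

Suppose this fails for some $\rho$. After rescaling we have solutions $u_j$, with rank one blow-ups $p_j\to p_\infty$, for which $E_j(1)\to0$ and $E_j(\rho)>C_3\rho E_j(1)$. By \eqref{Lip}, a subsequence of $w_j=(u_j-p_j)/E_j(1)$ converges uniformly in $B_{1/4}$ to some $w$. The first assertion gives $w=O(|x|^{2+\alpha})$. The operators
$$M\mapsto\big(F(D^2p_j+E_j(1)M)-1\big)/E_j(1)$$
converge locally uniformly to $M\mapsto a:M$, where $a=DF(D^2p_\infty)$. Hence $a:D^2w\le0$, with equality in $\{p_\infty>0\}\cup\{w>0\}$, and $w\ge0$ on the hyperplane $\{p_\infty=0\}$. After a linear change of variables, Proposition \ref{Thin} gives $|w|\le C|x|^3$. This is a contradiction if $C_3>C$.
\end{proof}

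\section{Comparison of singular points: the lower strata}

In this section $F\in C^1$ and $x_0\in\Sigma^k(u)$ with $k\le d-2$. Fix $r_*>0$ so small that $B_{10r_*}(x_0)\Subset\Omega$ and $A_x$ has rank at least $2$ on the compact set
$$S=\Sigma(u)\cap\overline B_{r_*}(x_0).$$
Constants may now depend on $u$, $F$ and $S$, but not on the points of $S$.

Let $\W$ be the family of the following functions, where $x,y\in S$ and $|e|=1$. To each we attach an \textit{order} $n$ and a matrix $a_w$:
\begin{align*}
w&=D_eu(x+\cdot),& n&=1,& a_w&=DF(A_x);\\
w&=u(y+\cdot)-u(x+\cdot),& n&=2,& a_w&=\int_0^1DF(tA_y+(1-t)A_x)\,dt.
\end{align*}
In both cases $|w(z)|\le C|z|^n$. Also, $w^+$ and $w^-$ are subsolutions for $\M^+$. For the first kind this is because $D_eu$ vanishes on $K$ and solves the linearized equation in $\{u>0\}$. For the second kind, note that $F(D^2u(y+\cdot))=1\ge F(D^2u(x+\cdot))$ in $\{w>0\}$, and symmetrically. Therefore
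\begin{equation}\label{LMP}
\|w\|_{L^\infty(B_r(z))}\le Cr^{-d/2}\|w\|_{L^2(B_{2r}(z))}.
\end{equation}

\begin{lem}\label{Compact}
Let $w_j\in\W$, $r_j\to0$ and $c_j>0$. Suppose that $\tilde w_j=c_jw_j(r_j\,\cdot)$ is bounded in $L^2_{loc}(U)$ for an open set $U$. Then, along a subsequence, $a_{w_j}\to a$ and $\tilde w_j\to w$ in $L^2_{loc}(U)$, where $a:D^2w=0$ in $U$.
\end{lem}

\begin{proof}
We may assume that the $w_j$ are of the same kind, with base points $x_j\to x$ and $y_j\to y$. For the first kind we set $y_j=x_j$. Let $Z=\ker A_x\cup\ker A_y$. By \eqref{LogRate} and \eqref{EK}, the rescalings of $u$ about $x_j$ and $y_j$ at scale $r_j$ converge to $p_x$ and $p_y$ in $C^2_{loc}(\R^d\setminus Z)$.

So on compact subsets of $U\setminus Z$, $\tilde w_j$ is a viscosity solution of a linear equation whose coefficients converge uniformly to $a$. By \eqref{LMP}, $\tilde w_j$ is locally uniformly bounded in $U$. By the interior H\"older estimate, a subsequence converges locally uniformly in $U\setminus Z$, hence in $L^2_{loc}(U)$. The limit is locally bounded in $U$ and solves $a:D^2w=0$ off $Z$. As $Z$ has codimension at least $2$, it is removable.
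\end{proof}

Let $H_w(r)^2$ be the average of $w^2$ over the ellipsoid $a_w^{1/2}B_r$. The next lemma is our substitute for Monneau's formula \cite{M}. Its proof is a three-circles argument of the kind used by Simon \cite{Si}.

\begin{lem}\label{Monneau}
For each $\delta\in(0,1)$ there is $r_\delta>0$ such that every $w\in\W$ of order $n$ satisfies
$$H_w(r/2)\le2^{\delta-n}H_w(r)\quad\text{for }r\le r_\delta.$$
\end{lem}

\begin{proof}
Let $\lambda=n-\delta$. We claim that, for small $r$ and uniformly in $w$,
$$H_w(r/2)>2^{-\lambda}H_w(r)\quad\Longrightarrow\quad H_w(r/4)>2^{-\lambda}H_w(r/2).$$
If not, normalize a sequence of counterexamples by $H_{w_j}(r_j)=1$ and apply Lemma \ref{Compact}. After a linear change of variables, the limit is a harmonic function in $B_1$ whose $L^2$ averages satisfy
$$H(1)\le1,\qquad H(1/2)\ge2^{-\lambda},\qquad H(1/4)\le2^{-\lambda}H(1/2).$$
Now $H(s)^2=\sum_{i\ge0}b_is^{2i}$ with $b_i\ge0$. By the Cauchy-Schwarz inequality,
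$$H(1/2)^2\le H(1)H(1/4)\le2^{-\lambda}H(1/2)\le H(1/2)^2.$$
Equality forces a single nonzero term, with $i=\lambda$. Since $\lambda$ is not an integer, the claim follows.

If the lemma failed at a small $r$, the claim would give $H_w(2^{-j}r)\ge c2^{-j\lambda}$ for some $c>0$ and all $j$. This contradicts $|w(z)|\le C|z|^n$.
\end{proof}

After decreasing $r_\delta$, the lemma and \eqref{LMP} give
\begin{equation}\label{SupDecay}
\|w\|_{L^\infty(B_s)}\le C(s/r)^{n-\delta}\|w\|_{L^\infty(B_r)}\quad\text{for }s\le r\le r_\delta.
\end{equation}
Since $u$ is Lipschitz, taking $r=r_\delta$ yields
\begin{equation}\label{Key}
\|u(y+\cdot)-u(x+\cdot)\|_{L^\infty(B_s)}\le C_\delta s^{2-\delta}|x-y|\quad\text{for }x,y\in S,\ s\le r_*.
\end{equation}

For $x\in S$ and $r\le r_*$, define a seminorm on $\R^d$ by
$$N_{x,r}(e)=r^{-1}\|D_eu\|_{L^\infty(B_r(x))}\le C|e|.$$
The next two lemmas say that $N_{x,r}$ is small on chords of $S$, and that it cannot drop suddenly as $r$ decreases.

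\begin{lem}\label{Chord}
If $\delta\in(0,1)$, $x,y\in S$ and $|x-y|\le4r$, then $N_{x,r}(y-x)\le C_\delta r^{2-\delta}$. If \eqref{Key} holds with $\delta=0$, so does this estimate.
\end{lem}

\begin{proof}
Let $e=(y-x)/|y-x|$ and $N(R)=N_{x,R}(e)$. Put
$$\bar w=\frac{u(y+\cdot)-u(x+\cdot)}{|y-x|}=\int_0^1D_eu\big(x+t(y-x)+\cdot\big)\,dt.$$
We claim that there is $\sigma\in(0,1)$ such that
$$N(R/4)\le\tfrac18N(R)+(\sigma R)^{-1}\|\bar w\|_{L^\infty(B_R)}\quad\text{whenever }|x-y|/\sigma\le R\le\sigma.$$
Otherwise take counterexamples with $\sigma\to0$. The functions $\tilde w=D_eu(x+R\,\cdot)/(RN(R))$ are bounded by $1$ in $B_1$, so a subsequence converges in $L^2_{loc}(B_1)$. The functions $\bar w(R\,\cdot)/(RN(R))$ are averages of translates of $\tilde w$ by at most $\sigma$, so they have the same limit. They are bounded by $4\sigma$, since $N(R/4)\le4N(R)$. Hence the limit is zero, and \eqref{LMP} gives $N(R/4)/N(R)\to0$. This is a contradiction.

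By \eqref{Key}, $N(R/4)\le\frac18N(R)+C_\delta R^{1-\delta}$ in the same range. Iterating from $R=\sigma$, we get $N(R)\le C_\delta R^{1-\delta}$ in that range. For $r\le\sigma^2/4$, take $R=4r/\sigma$ and use $N(r)\le(R/r)N(R)$. For larger $r$ the estimate is trivial.
\end{proof}

\begin{lem}\label{Doubling}
There is $C_0\ge1$ such that, for every small $\rho>0$,
$$N_{x,r}(e)\le C_0N_{x,\rho r}(e)+C_\rho r^{\alpha(\rho)}|e|\quad\text{for }x\in S,\ r\le r_*,\ e\in\R^d.$$
Here $C_0$ is independent of $\rho$, and $\alpha(\rho)\to1$ as $\rho\to0$.
\end{lem}

\begin{proof}
Let $|e|=1$ and $N(r)=N_{x,r}(e)$. We claim that there is $C_*\ge1$ such that, for each $\rho\le1/4$ and all $r$ below a threshold $r_\rho$,
\begin{equation}\label{Star}
N(\rho r)\le C_*N(\rho^2r)+C_*\rho N(r).
\end{equation}
Consider any sequence of points, directions and radii $r\to0$ with $N(r)>0$, and normalize as in the previous proof. By Lemma \ref{Compact}, along a subsequence the limit $w$ solves a constant coefficient equation, with $|w|\le1$ in $B_1$. By \eqref{SupDecay}, $w(0)=0$. Thus $|w(z)-b\cdot z|\le C|z|^2$ in $B_{1/2}$ for some vector $b$. Using \eqref{LMP}, we find
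$$\limsup\frac{N(\rho r)}{N(r)}\le C(|b|+\rho),\qquad\liminf\frac{N(\rho^2r)}{N(r)}\ge|b|-C\rho^2.$$
The constants do not depend on $\rho$, so \eqref{Star} follows by contradiction.

Let $f(r)=N(r)-2C_*N(\rho r)$ and assume $4C_*^2\rho\le1$. Substituting $N(r)=f(r)+2C_*N(\rho r)$ in \eqref{Star} gives $f(\rho r)\le2C_*\rho f(r)$ for $r\le r_\rho$. As $f\le C$, we obtain $f(r)\le C_\rho r^{\alpha(\rho)}$, where $\rho^{\alpha(\rho)}=2C_*\rho$.
\end{proof}

\section{The endpoint exponent}

\subsection{The Laplacian}
We keep the notation of Section 5. For the Laplacian, the loss $\delta$ can be removed.

\begin{prop}\label{Lossless}
If $F(M)=\operatorname{tr}M$, then \eqref{SupDecay} and \eqref{Key} hold with $\delta=0$.
\end{prop}

\begin{proof}
Let $w\in\W$ have order $n$. It is Lipschitz, and harmonic outside the set $Z=(K-x)\cup(K-y)$, where $y=x$ if $n=1$. Since $w^\pm$ are subharmonic, $\Delta(w^2)\ge2|\nabla w|^2$.

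Let $g_r$ be the harmonic function in $B_r$ that equals $w$ on $\partial B_r$. Write $g_r=\sum_Pc_P(r)P$, where $P$ runs over a basis of homogeneous harmonic polynomials that is orthonormal on $\partial B_1$. Denote the degree of $P$ by $i$, and define
\begin{gather*}
\Phi(r)=r^{1-d-2n}\int_{\partial B_r}w^2,\qquad I(r)=r^{2-d-2n}\int_{B_r}|\nabla(w-g_r)|^2,\\
l(r)=\sum_{P:\ i<n}r^{2(i-n)}c_P(r)^2.
\end{gather*}
For a.e.\ $r$,
\begin{align}
r\Phi'(r)&\ge2r^{2-d-2n}\int_{B_r}|\nabla w|^2-2n\Phi(r)\nonumber\\
&=2I(r)+2\sum_P(i-n)r^{2(i-n)}c_P(r)^2\ \ge\ 2I(r)-2n\,l(r).\label{Deriv}
\end{align}
We show that the low modes $l$ are dominated by $I$.

Fix $\sigma>0$. By \eqref{LogRate}, $Z\cap\overline B_r$ lies within distance $o(r)$ of two subspaces of codimension at least $2$, uniformly in $x,y$. So for small $r$ there is a Lipschitz function $\zeta$, equal to $1$ near $Z\cap\overline B_r$, with
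$$\int_{B_r}\big(|\nabla\zeta|^2+r^{-2}\zeta^2\big)\le\sigma^2r^{d-2}.$$
Let $i<n$. Green's identity gives
$$c_P(r)-c_P(r/2)=-\int_{B_r}\nabla w\cdot\nabla\varphi,\qquad\varphi(z)=P(z)\int_{\max\{|z|,r/2\}}^rs^{1-d-2i}\,ds.$$
Here $\varphi=0$ on $\partial B_r$ and $|\varphi|+r|\nabla\varphi|\le Cr^{2-d-i}$. Since $w$ is harmonic off $Z$, we may replace $\varphi$ by $\varphi\zeta$ in the integral. We may then replace $w$ by $w-g_r$. Thus
$$|c_P(r)-c_P(r/2)|\le C\sigma r^{n-i}I(r)^{1/2}.$$
Also $c_P(0^+)=0$, because $w=O(|z|^n)$. Summing over dyadic scales and using the Cauchy-Schwarz inequality, we get
$$l(r)\le C\sigma^2\sum_{m\ge0}2^{-m}I(2^{-m}r).$$

Let $s\le r/2$. For $t\le s$, Caccioppoli's inequality, Lemma \ref{Monneau} with $\delta=1/4$, and the subharmonicity of $w^2$ give
$$I(t)\le Ct^{-2n}H_w(2t)^2\le C(s/t)^{1/2}\Phi(2s).$$
Therefore
\begin{align*}
\int_s^rl\,\frac{dt}t&\le C\sigma^2\int_s^rI\,\frac{dt}t+C\sigma^2\sum_{m\ge0}2^{-m}\int_{2^{-m}s}^sI\,\frac{dt}t\\
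&\le C\sigma^2\int_s^rI\,\frac{dt}t+C\sigma^2\Phi(2s).
\end{align*}
Fix $\sigma$ small and integrate \eqref{Deriv} to get $\Phi(s)\le\Phi(r)+\frac12\Phi(2s)$. By induction, $\Phi(2^{-j}r)\le2\Phi(r)$ for all $j$. As $w^2$ is subharmonic, this gives \eqref{SupDecay} with $\delta=0$, and \eqref{Key} follows as before.
\end{proof}

\subsection{A counterexample}

\begin{prop}\label{Example}
In dimension $6$ there are an operator $F\in C^1$ satisfying \eqref{Assumption} and a solution to \eqref{OP} near $0$ for which $\Sigma^1(u)$ is a $C^1$ curve through $0$ that is not $C^{1,1}$ in any neighborhood of $0$.
\end{prop}

\begin{proof}
Write $x'=(x_1,\dots,x_5)$, $r=|x|$, $\hat x=x/r$ and $\ell=\log(1/r)$. Let
$$q=x_2^2+\dots+x_6^2-\tfrac53x_1^2,\qquad Q=x_1q.$$
The cubic $Q$ is harmonic. For a small fixed $\eta>0$, define near $0$
$$u=(\tfrac12-r)\,|x'+\eta\ell q\,e_1|^2=\tfrac12|x'|^2+\eta\ell Q-r|x'|^2+R.$$
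Here $D^mR=O(r^{4-m}\ell^2)$ for all $m$. The function $u$ is $C^2$ and nonnegative. Its zero set is a $C^1$ curve in the $(x_1,x_6)$-plane, along which
$$x_1=-(\eta+o(1))\,x_6^2\log(1/|x_6|).$$
This curve is not $C^{1,1}$ near $0$, and $D^2u$ has rank $5$ on it. It remains to find $F$ with $F(D^2u)=1$.

A computation gives $5-\Delta u=g-\Delta R$, where
$$g=10r+9|x'|^2/r+10\eta Q/r^2$$
is $1$-homogeneous. If $\eta=0$, $|x|=1$ and $\tau\perp x$ is a unit vector, then $D_{\tau\tau}g=10-9|x'|^2+18|\tau'|^2\ge1$. So for small $\eta$ we have $g(\hat x)\ge1$, and $D^2g\ge1/(2r)$ on $x^\perp$.

Next consider the map
$$\xi(x)=D^2u(x)e_1-e_1=\eta\ell Bx+H(x)+\nabla D_1R.$$
Here $B=\operatorname{diag}(-10,2,\dots,2)$, and $H$ is $1$-homogeneous and smooth away from $0$. We have
$$D\xi=\eta\ell B+O(1),\qquad D^2\xi=O(1/r),\qquad\partial_r^2\xi=-\eta B\hat x/r+O(\ell^2).$$
Thus $B^{-1}\xi$ is strictly monotone near $0$. So $\xi$ is a homeomorphism between neighborhoods of $0$, and a diffeomorphism away from $0$. Define $\Theta$ near $0$ by
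$$\Theta(\xi(x))=5-\Delta u(x).$$
Differentiating once gives $\nabla\Theta=O(1/\ell)$ and $\eta\ell\,\nabla\Theta\cdot B\hat x=g(\hat x)+o(1)$. In particular $\Theta$ is $C^1$ and $\nabla\Theta(0)=0$. Differentiating twice gives
$$(D\xi)^TD^2\Theta\,D\xi=D^2g-\nabla\Theta\cdot D^2\xi+O(\ell^2).$$
On $x^\perp$ this form is at least $1/(4r)$. Since $D^2g\,\hat x=0$, its radial entry is $(g(\hat x)+o(1))/(r\ell)$ and its mixed entries are $O(1/(r\ell))$. It is therefore positive definite for small $r>0$. Hence $\Theta$ is strictly convex on a small closed ball about $0$.

Let $\Theta^*$ be the Legendre transform of the restriction of $\Theta$ to that ball. It is strictly convex near $0$. So for small $\sigma\le1/2$,
$$\tilde\Theta(\xi)=\max_{|b|\le\sigma}\big(b\cdot\xi-\Theta^*(b)\big)$$
is convex, $C^1$ and $\sigma$-Lipschitz on $\R^6$, and it equals $\Theta$ near $0$. The operator
$$F(M)=\frac{\operatorname{tr}M+\tilde\Theta(Me_1-e_1)-\tilde\Theta(-e_1)}{5-\tilde\Theta(-e_1)}$$
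is $C^1$, satisfies \eqref{Assumption}, and has $F(D^2u)=1$ near $0$.
\end{proof}

\section{Covering scheme and proof of the main results}

We use Whitney's extension theorem \cite[Chapter VI]{St} in the following form. Let $S\subset\Sigma(u)$ be compact, let $\omega$ be a concave modulus of continuity, and suppose that
\begin{equation}\label{Whitney}
|A_x-A_y|\le\omega(|x-y|),\qquad|A_x(y-x)|\le\omega(|x-y|)\,|x-y|\qquad\text{on }S.
\end{equation}
Then there is a $C^{1,\omega}$ map $\Psi:\R^d\to\R^d$, constructed independently of $\omega$, with $\Psi(x)=0$ and $D\Psi(x)=A_x$ on $S$. By the implicit function theorem, near a point of $S\cap\Sigma^k(u)$ the set $S$ lies in a $k$-dimensional $C^{1,\omega}$ manifold.

For the lower strata in Theorem \ref{Main2} we do not know that $A_x$ is H\"older continuous, so we construct defining functions directly. The idea of working with convex sets of admissible jets is familiar from Fefferman's work on Whitney's problem \cite{Fe}. Below, $o(1)$ refers to $j\to\infty$.

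\begin{lem}\label{Cover}
Let $S\subset\R^d$ be compact. Let $r_j\downarrow0$ satisfy $r_{j+1}/r_j\to0$ and $r_{j+1}=r_j^{1+o(1)}$, and let $\omega_j=r_j^{1-o(1)}$ and $C_0\ge1$. Suppose that seminorms $N_{x,j}$ on $\R^d$ satisfy
\begin{equation}\label{AB}
N_{x,j}(y-x)\le\omega_jr_j,\qquad N_{x,j}(e)\le C_0N_{y,j+1}(e)+\omega_j|e|
\end{equation}
for all $e\in\R^d$ and all $x,y\in S$ with $|x-y|\le4r_j$.

Then there are numbers $\tau_J\to0$ with the following property. If $x_0\in S$ and $|\nu\cdot e|\le N_{x_0,J}(e)$ for all $e$, then there is a function $\Psi$, of class $C^{1,\alpha}$ for all $\alpha<1$, such that $\Psi=0$ on $S'=S\cap\overline B_{r_J}(x_0)$ and $|\nabla\Psi-\nu|\le\tau_J$.
\end{lem}

\begin{proof}
Let $b_j=C_0^{j-J}$. We construct smooth functions $\Psi_j$, $j\ge J$, such that for all $y\in S'$ and all $e$,
\begin{equation}\label{Ind}
|\Psi_j(y)|\le b_j\omega_jr_j,\qquad|\nabla\Psi_j(y)\cdot e|\le b_j\big(C_0N_{y,j+1}(e)+C_1\omega_j|e|\big).
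\end{equation}
Here $C_1\ge1$ depends only on $d$. By \eqref{AB}, we can start with $\Psi_J(z)=\nu\cdot(z-x_0)$.

Given $\Psi_j$, let $\{y_i\}$ be a maximal $r_{j+1}$-separated subset of $S'$. Take smooth functions $\theta_i\ge0$ supported in $B_{2r_{j+1}}(y_i)$, with $\sum\theta_i=1$ near $S'$ and $|D^m\theta_i|\le Cr_{j+1}^{-m}$ for $m\le2$. Their supports have bounded overlap.

A linear form bounded by a sum of two seminorms is a sum of two forms, one bounded by each seminorm. So \eqref{Ind} provides vectors $\nu_i$ with
$$|\nu_i\cdot e|\le b_{j+1}N_{y_i,j+1}(e)\ \text{ for all }e,\qquad|\nu_i-\nabla\Psi_j(y_i)|\le C_1b_j\omega_j.$$
Put $\ell_i(z)=\nu_i\cdot(z-y_i)$ and
$$\Psi_{j+1}=\Psi_j+\sum_i\theta_i(\ell_i-\Psi_j).$$
Near $S'$ we have $\Psi_{j+1}=\sum\theta_i\ell_i$. If $y\in S'$ is in the support of $\theta_i$, then \eqref{AB} gives
$$|\ell_i(y)|\le b_{j+1}\omega_{j+1}r_{j+1},\qquad|\nu_i\cdot e|\le b_{j+1}\big(C_0N_{y,j+2}(e)+\omega_{j+1}|e|\big).$$
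Since $\nabla\Psi_{j+1}(y)=\sum\theta_i(y)\nu_i+\sum\ell_i(y)\nabla\theta_i(y)$, we obtain \eqref{Ind} for $j+1$.

Let $\Gamma_j=\|D^2\Psi_j\|_{L^\infty}$, so that $\Gamma_J=0$. Taylor's formula at $y_i$ gives
$$\|D^m(\Psi_{j+1}-\Psi_j)\|_{L^\infty}\le Cr_{j+1}^{2-m}\big(\Gamma_j+b_j\omega_jr_jr_{j+1}^{-2}\big),\qquad m=0,1,2.$$
As $r_{j+1}/r_j\to0$, we have $C^j=r_j^{-o(1)}$ for every fixed $C$. Hence $\Gamma_{j+1}\le C\Gamma_j+r_j^{-o(1)}$, and then $\Gamma_j\le r_j^{-o(1)}$, uniformly in $J$, $x_0$ and $\nu$. By interpolation,
$$\|\Psi_{j+1}-\Psi_j\|_{C^{1,\alpha}}\le r_j^{1-\alpha-o(1)}.$$
These bounds are summable for every $\alpha<1$. The limit $\Psi$ vanishes on $S'$ by \eqref{Ind}, and $|\nabla\Psi-\nu|\le\sum_{j\ge J}r_j^{1-o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Uniqueness of blow-ups is contained in Proposition \ref{Unique}. Suppose that $|u(x+z)-p_x(z)|\le\omega(|z|)|z|^2$ for all $x$ in a compact set $S\subset\Sigma(u)$ and all small $z$. Comparing the polynomials $p_x(\cdot-x)$ and $p_y(\cdot-y)$ on $B_{|x-y|}(x)$ gives \eqref{Whitney}, with a multiple of $\omega$. By \eqref{LogRate}, we can take $\omega(r)=C|\log r|^{-c}$ for small $r$. The top stratum is relatively closed, and on it we can take $\omega(r)=Cr^\alpha$ by Proposition \ref{TopDecay}.
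\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
For the top stratum, argue as above with the second part of Proposition \ref{TopDecay}. The counterexample is Proposition \ref{Example}.

Let $x_0\in\Sigma^k(u)$ with $k\le d-2$, and let $S$ be as in Section 5. Choose small numbers $\rho_j\le1/10$ tending to $0$ so slowly that the constants of Lemma \ref{Doubling} satisfy $C_{\rho_j}+1/\rho_j\le j$ for large $j$. Put $r_1=r_*/5$, $r_{j+1}=5\rho_jr_j$ and $N_{x,j}=N_{x,r_j}$. Then $j=r_j^{-o(1)}$, so $r_{j+1}=r_j^{1+o(1)}$. For $x,y\in S$ with $|x-y|\le4r_j$, Lemma \ref{Doubling} gives
$$N_{x,j}(e)\le5N_{y,5r_j}(e)\le5C_0N_{y,j+1}(e)+r_j^{1-o(1)}|e|.$$
Lemma \ref{Chord} holds for every $\delta>0$, so $N_{x,j}(y-x)\le r_j^{2-o(1)}$. Thus Lemma \ref{Cover} applies.

Let $\xi_1,\dots,\xi_{d-k}$ be an orthonormal basis of the range of $A_{x_0}$, and set
$$\nu^i=r_J^{-1}\nabla u(x_0+r_J\xi_i).$$
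Then $|\nu^i\cdot e|\le N_{x_0,J}(e)$ for all $e$, and $\nu^i\to A_{x_0}\xi_i$ as $J\to\infty$. For large $J$, Lemma \ref{Cover} yields $d-k$ functions with linearly independent gradients. They vanish on $\Sigma(u)\cap B_{r_J}(x_0)$ and are $C^{1,\alpha}$ for all $\alpha<1$. Their common zero set is the required manifold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}]
Let $S$ be as in Section 5, and let $x,y\in S$ be close. By Proposition \ref{Lossless}, we may take $\delta=0$ in \eqref{Key}. Dividing by $s^2$ and letting $s\to0$ gives
$$|A_x-A_y|\le C|x-y|.$$
Similarly, \eqref{SupDecay} with $\delta=0$ and $w=D_eu(x+\cdot)$ gives $|A_xe|\le CN_{x,r}(e)$ for small $r$. Take $r=|x-y|$ and use Lemma \ref{Chord} with $\delta=0$ to get
$$|A_x(y-x)|\le C|x-y|^2.$$
So \eqref{Whitney} holds with $\omega(r)=Cr$, and the theorem follows.
\end{proof}

\end{document}
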